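# Large deviations and sharp rarefaction for the topology of random real hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z_n\subset\mathbb{RP}^d$ be a Kostlan random hypersurface of degree $n$. We prove that each Betti number of $Z_n$, including the number of components, satisfies a large deviation principle at speed $n^{d/2}$ and is exponentially concentrated. The same holds for the Bargmann–Fock field. For these ensembles this settles, in every dimension, the concentration problem left open by Nazarov and Sodin. We also show that the total Betti number exceeds $m$ with probability $\exp(-\Theta(m^{1+2/d}/n))$ throughout the range $Cn^{d/2}\le m\le cn^d$. In particular, maximal hypersurfaces have probability at most $e^{-cn^{d+1}}$; the previous bound was $e^{-cn}$.

## 1. Introduction

Fix $d\ge1$. The Kostlan polynomial of degree $n$ is
$$P(X_0,\dots,X_d)=\sum_{|\alpha|=n}\xi_\alpha\sqrt{n!/\alpha!}\;X^\alpha ,$$
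where the $\xi_\alpha$ are independent real standard Gaussians. Let $Z_n\subset\mathbb{RP}^d$ be its zero set. We write $b_i$ for Betti numbers over $\mathbb Z/2$, and $b_*=\sum_i b_i$. The local scaling limit of $P$ is the Bargmann–Fock field $F$ on $\mathbb R^d$, with covariance $e^{-|x-x'|^2/2}$. Unless stated otherwise, $c,C>0$ depend only on $d$ and may change from line to line.

### Previous results

*Typical behaviour.* Gayet and Welschinger [GW2, GW3] proved that $\mathbb E\,b_i(Z_n)\asymp n^{d/2}$ for $0\le i<d$. Nazarov and Sodin [NS2] proved a law of large numbers for $b_0$. Wigman [W] extended their method to the Betti numbers of components of microscopic diameter.

*Rarefaction.* The largest possible value of $b_*(Z_n)$ has order $n^d$. Gayet and Welschinger [GW1] showed that maximal curves are exponentially rare in $n$. Ancona [A] extended this to hypersurfaces of real algebraic varieties of any dimension. For the Kostlan ensemble, the best bound we know is due to Diatta and Lerario [DL]:
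$$\mathbb P\big(b_*(Z_n)\ge an^d\big)\le C_ae^{-c_an}\qquad(a>0).$$

*Concentration.* Exponential concentration of $b_0$ is known for random Laplace eigenfunctions [NS1, R, Pr]. Nazarov and Sodin [NS2, §1.6.3] left it open for their other ensembles, which include Kostlan's. They identified small components as the obstacle. In dimension one, Basu, Dembo, Feldheim and Zeitouni [BDFZ] proved exponential concentration for a class of stationary processes that includes $F$.

For $F$ in dimension $d\ge2$, the best results we know are lower-tail bounds below volume order [RV, BMR] and McAuley's superpolynomial two-sided bound [M]. The number of critical points in a bounded set is known to have all polynomial moments [GS, AL].

### New results

**Theorem 1 (sharp rarefaction).** Let $n\ge C$.

(a) If $m\ge Cn^{d/2}$, then $\mathbb P(b_*(Z_n)\ge m)\le\exp(-c\,m^{1+2/d}/n)$.

(b) If $n^{d/2}\le m\le cn^d$, then $\mathbb P(b_i(Z_n)\ge m\text{ for all }0\le i<d)\ge\exp(-C\,m^{1+2/d}/n)$.

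Thus $\mathbb P(b_*(Z_n)\ge an^d)\le\exp(-c\,a^{1+2/d}n^{d+1})$ for every $a>0$ and all large $n$. For small $a$, the order of the exponent is optimal. For example, a random plane curve is maximal with probability at most $e^{-cn^3}$.

**Theorem 2 (large deviations).** Let $0\le i<d$. Then $b_i(Z_n)/n^{d/2}$ satisfies a large deviation principle (LDP) at speed $n^{d/2}$ with a convex good rate function $\mathcal I_i$. This function has exactly one zero $\nu_i>0$, and $\mathcal I_i(x)\asymp x^{1+2/d}$ as $x\to+\infty$. In particular, $\mathbb E\,b_i(Z_n)/n^{d/2}\to\nu_i$, and for each $\delta>0$ there is $c_\delta>0$ such that, for large $n$,
$$\mathbb P\big(|b_i(Z_n)-\nu_in^{d/2}|\ge\delta n^{d/2}\big)\le e^{-c_\delta n^{d/2}}.$$

**Theorem 3 (Bargmann–Fock).**

(a) Let $U$ be a union of $v\ge1$ unit cubes, and let $m\ge Cv$. The probability that $F$ has at least $m$ critical points in $U$ is at most $\exp(-cm(m/v)^{1/d})$. In particular, this count has all exponential moments.

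(b) For $0\le i<d$, the variable $T^{-d}b_i(\{F=0\}\cap[-T,T]^d)$ satisfies an LDP at speed $T^d$, with a convex good rate function that has exactly one zero. The same holds for the number of components of $\{F=0\}$ contained in $(-T,T)^d$.

### Method

The scheme behind Theorem 2 comes from the work of Hirsch, Jahnel, Keeler and Patterson on wireless networks [HJKP]. They truncate a non-local functional and bound the error by a count of pivotal points. They show that this count is superexponentially negligible, and then pass to independent blocks whose parameters depend on their macroscopic position.

For us, the pivotal points are critical points of the field, and the main task is to bound their number. The Kac–Rice formula handles points at which the gradients are quantitatively independent, but small components produce tight clusters. We show that a fixed proportion of any cluster is sufficiently independent (Lemmas 6 and 7). It follows that each critical point with Hessian determinant about $e^{-t}$ costs a factor $e^{-ct}$ in probability.

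## 2. Two Gaussian estimates

Let $H_s$ be the space of complex forms of degree $s$ in $X_0,\dots,X_d$, and let $D_s=\dim H_s$. Give $H_s$ the Bombieri–Weyl norm, for which the monomials $\sqrt{s!/\alpha!}\,X^\alpha$ are orthonormal. We use the following standard facts.

* $U(d+1)$ acts unitarily and irreducibly on $H_s$.
* On the unit sphere of $\mathbb C^{d+1}$, with its uniform probability measure, $|p|\le\|p\|$ and $\|p\|^2=D_s\int|p|^2$.
* $\|pq\|\le\|p\|\,\|q\|$.

The space $\mathbb{RP}^d$ is the union of the $d+1$ *charts* $\{|X_j|=\max_k|X_k|\}$. Each is a copy of $\Omega=[-1,1]^d$, and $P$ has the same law in all of them. In the chart $j=0$ put
$$f(x)=P(1,x)\,(1+x\cdot x)^{-n/2}.$$

Fix a small $\varepsilon_0=\varepsilon_0(d)>0$. For an integer $1\le N\le\varepsilon_0n$, put $\rho=\sqrt{N/n}$. An *$N$-cell* is a cube $a+[-\rho,\rho)^d$, with $a\in2\rho\mathbb Z^d$, that meets $\Omega$. Its *cell coordinates* are $y=(x-a)/\rho$. Define
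$$\|P\|_a=\sup\big\{|P(1,x)|(1+|x|^2)^{-n/2}:\ x\in\mathbb C^d,\ |y|_\infty\le4\big\}.$$

**Lemma 4.** On the polydisc $|y|_\infty\le4$, the function $f$ is holomorphic and $|f|\le e^{CN}\|P\|_a$. For every set $\mathcal A$ of $N$-cells,
$$\mathbb E\exp\Big(c\sum_{a\in\mathcal A}\|P\|_a^2\Big)\le\exp(CN^d|\mathcal A|).$$

*Proof.* The first claim follows from $\operatorname{Re}(1+x\cdot x)=1+|x|^2-2|\operatorname{Im}x|^2$ and $|\operatorname{Im}x|^2\le CN/n$.

Write $[P](\zeta)=|P(\zeta)|/|\zeta|^n$ on $\mathbb{CP}^d$, equipped with its normalised volume. Rotate $\zeta$ to $(1,0)$ and apply the sub-mean value inequality to $|P(1,\cdot)|^2$. This gives
$$[P](\zeta)^2\le CD_n\int_{B(\zeta,n^{-1/2})}[P]^2 .$$
The $n^{-1/2}$-neighbourhoods of the polydiscs have bounded overlap, and each has volume at most $C\rho^{2d}$. Let $W$ be their union over $\mathcal A$. Then $\sum_a\|P\|_a^2\le Cq(P)$, where $q(P)=D_n\int_W[P]^2$.

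The quadratic form $q$ has eigenvalues in $[0,1]$, and its trace is $D_n\operatorname{vol}(W)\le CN^d|\mathcal A|$. Hence $\mathbb Ee^{q(P)/4}\le e^{\operatorname{tr}(q)/2}$, which proves the claim. ∎

For a polynomial $p(y)$, let $\|p\|_1$ be the sum of the absolute values of its coefficients. Call a finite set $S\subset[-1,1]^d$ **$(s,B)$-interpolating** if for each $z\in S$ there is a real polynomial $p_z$ with
$$\deg p_z\le s,\qquad\|p_z\|_1\le B,\qquad p_z(z')=\delta_{zz'}\quad(z'\in S).$$
This property passes to subsets, and it implies $|S|\le(s+1)^d$. For a subset of a cell, it always refers to cell coordinates.

**Lemma 5.** Let $B\ge e^N$. Let $S$ be a union of $(N,B)$-interpolating sets lying in distinct $N$-cells, whose centres are at mutual distance at least $C_0\sqrt{(\log B)/n}$. Then every subfamily of the variables
$$f(z),\quad\rho\,\partial_jf(z)\qquad(z\in S,\ 1\le j\le d)$$
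has a joint density bounded by $B^{C_1|S|}$. Here $C_0,C_1$ depend only on $d$.

*Proof.* We construct an approximately dual family of peak polynomials. Fix a cell with centre $a$. Put $N'=2N+1$, $X'=(X_1,\dots,X_d)$ and $\ell_a=(X_0+a\cdot X')/\sqrt{1+|a|^2}$. For a polynomial $g$ of degree at most $N'$, define
$$\hat g=\ell_a^{\,n-N'}X_0^{N'}\,g\Big(\frac{X'-aX_0}{\rho X_0}\Big)\in H_n .$$
The linear forms $X_j-a_jX_0$ are orthogonal to $\ell_a$. If $H$ is a product of $k\le N'$ of them, then
$$\|\ell_a^{\,n-N'}H\|^2=\binom{n-N'+k}{k}^{-1}\|H\|^2\le(C\rho^2)^k .$$
Therefore $\|\hat g\|\le C^N\|g\|_1$.

In the chart, $\hat g(1,x)(1+|x|^2)^{-n/2}=\psi_a\,g(y)$, where
$$\psi_a=\gamma^{\,n-N'}(1+|x|^2)^{-N'/2}$$
and $\gamma(x)$ is the cosine of the angle between $(1,a)$ and $(1,x)$. On $[-2,2]^d$ we have $c|x-a|^2\le1-\gamma^2\le|x-a|^2$ and $|\nabla\gamma|\le C|x-a|$. Hence $\psi_a\ge e^{-CN}$ on the cell, and for $x\in[-2,2]^d$,
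$$|\psi_a|+|\nabla_y\psi_a|\le CN(1+|y|)e^{-cN|y|^2}.$$

Regard the variables in the statement as linear functionals. Let $\mu$ be one of them, based at a point $z$ of this cell. At $z$, the function $\psi_ap_z^2$ has value at least $B^{-C}$ and $y$-gradient at most $B^C$. It vanishes to second order at the other points of $S$ in the cell. So there is an affine $\lambda$ with $\|\lambda\|_1\le B^C$ such that $g_\mu=p_z^2\lambda$ satisfies
$$\nu(\psi_ag_\mu)=\delta_{\mu\nu}\qquad\text{for all functionals }\nu\text{ based in this cell.}$$
Moreover $\|\hat g_\mu\|\le B^C$.

If $\nu$ is based at a point with $|y|=u\ge1$, then
$$|\nu(\psi_ag_\mu)|\le B^Cu^{N'+1}e^{-cNu^2}\le B^{C'}e^{-cNu^2/2}.$$
Each cell carries at most $(d+1)(N+1)^d\le B^C$ functionals. The sum of $|\nu(\psi_ag_\mu)|$ over all $\nu$ in other cells is therefore at most $B^{C-cC_0^2}$. This is at most $1/2$ if $C_0$ is large.

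For any subfamily of $k$ functionals, the matrix $(\nu(\hat g_\mu))$ thus has determinant at least $2^{-k}$ in absolute value. The covariance matrix $\Gamma$ of the subfamily is the Gram matrix of the functionals. The Cauchy–Schwarz inequality in the $k$-th exterior power and Hadamard's inequality give
$$4^{-k}\le\det\Gamma\cdot\prod_\mu\|\hat g_\mu\|^2 .$$
Since $k\le(d+1)|S|$, we obtain $\det\Gamma\ge B^{-C|S|}$. ∎

## 3. Reducing the degree of interpolation

The next lemma is deterministic. It is a quantitative analogue of the classical doubling bound for Hilbert functions. By keeping a fixed proportion of the points, we can divide the degree by $M$ and also take the $M$-th root of the interpolation constant.

**Lemma 6.** Let $M,N\ge1$ be integers and let $A\ge1$. Every $(MN,A^M)$-interpolating set $K$ has an $(N,C^NA)$-interpolating subset $S$ with
$$|S|\ge\frac{|K|}{18M^{2d}}.$$
The constant $C$ depends only on $d$.

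*Proof.* Let $k=|K|\ge1$, $D=D_{MN}$ and $D'=D_N$. Then $k\le D\le M^dD'$. Identify $z\in K$ with the unit vector $(1,z)/|(1,z)|$. After homogenising, we have Lagrange polynomials for $K$ in $H_{MN}$ of norm at most $A_1^M$, where $A_1=(d+1)^{N/2}A$.

*Step 1: rotated copies of $K$ control most of $H_{MN}$.* Let $\Pi$ be the orthogonal projection onto the span of the vectors representing evaluation at the points of $K$. It has rank $k$. Since $\Pi u$ is the interpolant of $u|_K$ of least norm,
$$\|\Pi u\|\le kA_1^M\max_K|u|.$$

Put $J=\lceil8M^dD/k\rceil\le9M^dD/k$ and $\mu=Jk/D\ge8M^d$. Let $U_1,\dots,U_J$ be independent Haar unitaries. Let $\Pi_j$ be the projection associated with $U_jK$, and let $T=\sum_j\Pi_j$. By Schur's lemma, $\mathbb E\Pi_j=(k/D)\mathrm{Id}$. Hence
$$\mathbb E\operatorname{tr}(T-\mu)^2=J(k-k^2/D)\le\mu D .$$
Fix unitaries for which $\operatorname{tr}(T-\mu)^2\le\mu D$. At most $4D/\mu\le D'/2$ eigenvalues of $T$ are below $\mu/2$. So there is a subspace $E\subset H_{MN}$ of codimension at most $D'/2$ such that
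$$\|u\|\le\langle Tu,u\rangle^{1/2}\le k\sqrt J\,A_1^M\max_{\bigcup_jU_jK}|u|\qquad(u\in E).\tag{1}$$

*Step 2: choice of $S$.* Define $\delta$ by $\delta^{-1}=2A_1\sqrt{D'}\,(k\sqrt J)^{1/M}$. Since $k\sqrt J\le3M^{3d/2}D'$ and $M^{1/M}\le2$, we have $\delta^{-1}\le C^NA$.

Let $e_z\in H_N$ represent evaluation at $z$. Choose $S\subset K$ to maximise
$$\delta^{-2|S|}\det\big(\langle e_z,e_{z'}\rangle\big)_{z,z'\in S},$$
where the empty set has value $1$.

Removing a point cannot increase this quantity. So each $e_z$ with $z\in S$ is at distance at least $\delta$ from the span of the others, and $S$ has Lagrange polynomials in $H_N$ of norm at most $\delta^{-1}$. Dehomogenise them and take real parts. Since $\|g(1,\cdot)\|_1\le(d+1)^{N/2}\|g\|$, the set $S$ is $(N,C^NA)$-interpolating.

Adding a point cannot increase the quantity either. So every $e_z$ with $z\in K$ is within $\delta$ of the span of $\{e_{z'}:z'\in S\}$. Consequently,
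$$g\in H_N,\quad g|_S=0\quad\Longrightarrow\quad\max_K|g|\le\delta\|g\|.\tag{2}$$

*Step 3: $S$ is large.* Suppose that $J|S|<D'/2$. The forms $g\in H_N$ vanishing on $\bigcup_jU_jS$ then form a complex space of dimension greater than $D'/2$. The condition $g^M\in E$ consists of at most $D'/2$ homogeneous polynomial equations. By the projective dimension theorem, it has a solution $g$ in this space with $\|g\|=1$.

We have $\|g^M\|\ge\sup|g|^M\ge D'^{-M/2}$. Applying (1), and then (2) to each rotated copy, gives
$$D'^{-M/2}\le\|g^M\|\le k\sqrt J\,A_1^M\delta^M=2^{-M}D'^{-M/2},$$
a contradiction. Thus $|S|\ge D'/(2J)\ge k/(18M^{2d})$. ∎

## 4. The tail of the number of critical points

We need to count critical points on the faces of a grid as well as in its open cubes. Fix $h\ge n^{-1/2}$ and $I\subset\{1,\dots,d\}$. A *flat* is obtained by fixing each coordinate $x_j$, $j\notin I$, at a value in $h\mathbb Z$. In this section a *critical point* is a point of a flat at which $\partial_jf=0$ for all $j\in I$. Put
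$$\Delta(x)=\big|\det\big(n^{-1}\partial_j\partial_kf(x)\big)_{j,k\in I}\big|.$$
Almost surely $\Delta>0$ at every critical point [AW, Proposition 6.5]. All constants below are independent of $h$.

**Lemma 7.** Let $t\ge N$, and consider an $N$-cell with $\|P\|_a\le e^t$. Every finite set $K$ of critical points in this cell with $\Delta\ge e^{-t}$ is $(C_2\min(t,n),\,e^{C_2t})$-interpolating, where $C_2=C_2(d)$. In particular, $|K|\le C\min(t,n)^d$.

*Proof.* We use the classical Bezoutian construction. Work in cell coordinates and put $G=(\partial f/\partial y_j)_{j\in I}$. For $z\in K$, let
$$A_z(y)=\int_0^1D_IG(z+\tau(y-z))\,d\tau ,$$
where $D_I$ is the derivative in the variables indexed by $I$. On the flat through $z$ we have $G(y)=A_z(y)(y-z)_I$. So $\det A_z$ vanishes at all other critical points of that flat, while $|\det A_z(z)|=N^{|I|}\Delta(z)\ge e^{-t}$. Define
$$w_z(y)=\frac{\det A_z(y)}{\det A_z(z)}\prod_{j\notin I}\ \prod_{\beta\ne z_j}\frac{y_j-\beta}{z_j-\beta},$$
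where $\beta$ runs over the grid values of $y_j$ in $[-1,1]$. Then $w_z(z')=\delta_{zz'}$ on $K$.

The grid values are $N^{-1/2}$-separated. So the double product has at most $C\sqrt N$ factors, each at most $4\sqrt N$ on $|y|_\infty\le3$. By Lemma 4 and Cauchy's estimates, $|w_z|\le e^{Ct}$ on this polydisc. The Taylor coefficients of $w_z$ are therefore bounded by $e^{Ct}3^{-|\alpha|}$, and they are real.

Suppose that $t\le n$. Truncate $w_z$ at degree $s=\lceil C't\rceil$. For large $C'$, the error on $[-1,1]^d$ is at most $1/(2k_0)$, where $k_0=(s+1)^d+1$. On any subset of $K$ with at most $k_0$ points, the matrix of values of the truncations has an inverse with absolute row sums at most $2$. Since $k_0$ polynomials of degree at most $s$ are linearly dependent, $|K|<k_0$. Applying the inverse matrix gives the required interpolants.

Suppose that $t>n$. Use the same construction with $G$ replaced by $(1+x\cdot x)^{n/2+1}G$, which is polynomial of degree at most $n+1$. The multiplier is at least $1$ at real points and at most $e^{Cn}\le e^{Ct}$ on the polydisc. The same bounds hold, and $w_z$ is now itself a polynomial of degree at most $Cn$. ∎

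Let $\operatorname{Crit}(U)$ be the number of critical points in a Borel set $U\subset\Omega$.

**Proposition 8.** Let $n\ge C$. If $U$ is covered by $v\ge1$ axis-parallel cubes of side $n^{-1/2}$, then
$$\mathbb P(\operatorname{Crit}(U)\ge m)\le\exp\big(-cm(m/v)^{1/d}\big)\qquad(m\ge Cv).\tag{3}$$
Moreover,
$$\mathbb P(\operatorname{Crit}(\Omega)\ge m)\le\exp\big(-c\,m^{1+2/d}/n\big)\qquad(m\ge Cn^{d/2}).\tag{4}$$

*Proof.* If $I=\emptyset$, then $\operatorname{Crit}(U)\le2^dv$ and there is nothing to prove. Assume $I\ne\emptyset$.

We will choose $\varepsilon\le\varepsilon_0$ and then $t_0\ge1/\varepsilon$, both depending only on $d$. Assume $n\ge t_0$. For $t\in\{t_0,2t_0,4t_0,\dots\}$, put $N_t=\lfloor\varepsilon\min(t,n)\rfloor$. We call the $N_t$-cells the *cells of scale $t$*. Such a cell is *tame* if $\|P\|_a\le e^t$. Let $v_t\le2^dv$ be the number of cells of scale $t$ that meet $U$.

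*Step 1: critical points with small Hessian.* Let $X_t$ count the critical points in $U$ that lie in tame cells of scale $t$ and satisfy $e^{-t}\le\Delta<e^{-t/2}$. We claim that
$$\mathbb P(X_t\ge m)\le e^{Cv-ctm}\qquad(m>0).\tag{5}$$

Write $N=N_t$ and $M=\lceil2C_2/\varepsilon\rceil$. By Lemma 7, the points counted in any one cell are $(MN,(e^{\varepsilon t})^M)$-interpolating. By Lemma 6, a proportion at least $c(\varepsilon)$ of them form an $(N,B)$-interpolating set, where
$$B=e^{C_3\varepsilon t}\ge e^N .$$
It is essential that $C_3$ does not depend on $\varepsilon$.

Colour the cells with at most $C(\varepsilon)$ colours so that cells of the same colour are separated as in Lemma 5. This is possible for $t\le n$ because the required distance is at most $C\rho$. For $t>n$ there are at most $C(\varepsilon)$ cells in total.

Thus, if $X_t\ge m$, there is a tuple of $r=\lceil c(\varepsilon)m\rceil$ critical points that satisfies the hypotheses of Lemma 5 and has $\Delta<e^{-t/2}$ at each point. Order the tuple by cells. There are at most $2^{v_t+r}$ ways to choose the number of points in each cell, and at most $(CN^{d/2})^r$ ways to choose their flats.

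Fix these choices. In cell coordinates, consider the Gaussian map
$$\Phi(y^1,\dots,y^r)=\big(\nabla_If(y^1),\dots,\nabla_If(y^r)\big)$$
on the product of the flats. Its domain and target both have dimension $r|I|$. Our tuple is a zero of $\Phi$ at which $|\det D\Phi|<\tau:=(N^de^{-t/2})^r$. It belongs to the deterministic set $O\subset[-1,1]^{r|I|}$ on which the density of $\Phi$ is bounded by $B^{C_1r}$.

By the weighted Kac–Rice formula [AW, Theorem 6.4], the expected number of such zeros is
$$\int_O\mathbb E\big[|\det D\Phi(\mathbf y)|\,\mathbf 1_{|\det D\Phi(\mathbf y)|<\tau}\ \big|\ \Phi(\mathbf y)=0\big]\,p_{\Phi(\mathbf y)}(0)\,d\mathbf y\ \le\ \tau\,B^{C_1r}\,2^{dr}.$$
Consequently,
$$\mathbb P(X_t\ge m)\le2^{v_t}\big(Ct^{3d/2}e^{-t/2+C_1C_3\varepsilon t}\big)^r .$$
Fix $\varepsilon$ with $C_1C_3\varepsilon\le1/8$. For large $t_0$ the bracket is at most $e^{-t/4}$. This proves (5).

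*Step 2: levels.* Let $W_t$ count the cells of scale $t$ that meet $U$ and are not tame. If $t_0$ is large, Lemma 4 gives, for every integer $j\ge1$,
$$\mathbb P(W_t\ge j)\le2^{v_t}\exp\big(j(Ct^d-ce^{2t})\big)\le\exp(Cv-jt^{d+1}).\tag{6}$$

The *level* of a critical point is the least $t$ such that $\Delta\ge e^{-t}$ there and its cell of scale $t$ is tame. The level is almost surely finite, since $\Delta>0$ and $\|P\|_a\le\|P\|$. Let $Y_t$ count the points of level $t$ in $U$. Lemma 7 gives the deterministic bound
$$Y_t\le C\min(t,n)^d\,v_t.\tag{7}$$

A point of level $t>t_0$ is either counted by $X_t$ or lies in a non-tame cell of scale $t/2$. Such a cell meets at most $2^d$ cells of scale $t$. By Lemma 7 again, $Y_t\le X_t+Ct^dW_{t/2}$. So (5) and (6) give
$$\mathbb P(Y_t\ge m)\le2e^{Cv-ctm}\qquad(t>t_0,\ m>0).$$

*Step 3: summation.* For any scale $T$ and any $m\ge1$,
$$\mathbb P\Big(\sum_{t>T}Y_t\ge\frac m2\Big)\le\sum_{l\ge1}\mathbb P\Big(Y_{2^lT}\ge\frac m{4l^2}\Big)\le Ce^{Cv-cTm}.\tag{8}$$
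By (7), $\sum_{t\le T}Y_t\le CT^dv$. If $m/v$ is large, we can choose a scale $T\asymp(m/v)^{1/d}$ for which this is at most $m/2$. Then (8) gives (3).

For $U=\Omega$, take $v\asymp n^{d/2}$ and use the better bound $v_t\le C(n/\min(t,n))^{d/2}$. Now (7) gives $\sum_{t\le T}Y_t\le C(nT)^{d/2}$. We may therefore choose $T\asymp m^{2/d}/n$, and (8) gives (4). ∎

## 5. From critical points to topology

Let $h=1/q$, where $q$ is an integer with $1\le q\le\sqrt n$. Subdivide each chart into cubes of side $h$. The subdivisions agree on common boundaries and decompose $\mathbb{RP}^d$ into embedded cubes. We write $Q$ for a closed cube of dimension $d$, and $\sigma,\tau$ for closed faces of any dimension. Each face lies in at most $C$ others.

Let $\operatorname{crit}(\sigma)$ count the critical points of $f|_\sigma$ in the relative interior of $\sigma$. A vertex counts as one critical point. This number does not depend on the chart.

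The vector $(f(x),\nabla f(x))$ is nondegenerate. By [AW, Propositions 6.5 and 6.11], almost surely every $f|_\sigma$ has only nondegenerate critical points, none of them on $\partial\sigma$ or at level $0$.

Under these conditions, Morse theory on manifolds with corners [GM] bounds the total Betti number of each of $\sigma\cap\{f\le0\}$ and $\sigma\cap\{f\ge0\}$ by $\sum_{\tau\subset\sigma}\operatorname{crit}(\tau)$. By Mayer–Vietoris,
$$b_*(Z_n\cap\sigma)\le C\sum_{\tau\subset\sigma}\operatorname{crit}(\tau).\tag{9}$$

Let $\mathcal X$ be a subcomplex of dimension $k$, with $(k-1)$-skeleton $\mathcal X'$. All the sets involved are compact and semialgebraic, so excision gives
$$H_*(Z_n\cap\mathcal X,Z_n\cap\mathcal X')=\bigoplus_{\dim\sigma=k}H_*(Z_n\cap\sigma,Z_n\cap\partial\sigma).$$
The long exact sequences of these pairs imply
$$\Big|b_i(Z_n\cap\mathcal X)-\sum_{\dim\sigma=k}b_i(Z_n\cap\sigma)\Big|\le b_*(Z_n\cap\mathcal X')+\sum_{\dim\sigma=k}b_*(Z_n\cap\partial\sigma).$$
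Induction on $k$, together with (9), yields
$$b_*(Z_n\cap\mathcal X)\le C\sum_{\sigma\subset\mathcal X}\operatorname{crit}(\sigma),\tag{10}$$
$$\Big|b_i(Z_n)-\sum_Qb_i(Z_n\cap Q)\Big|\le C\sum_{\dim\sigma<d}\operatorname{crit}(\sigma).\tag{11}$$

**Proof of Theorem 1(a).** Use (10) with $q=1$ and $\mathcal X=\mathbb{RP}^d$. Then apply (4) in each of the $d+1$ charts, for each of the $2^d$ sets $I$. ∎

## 6. Proof of Theorem 1(b)

We use a barrier argument in the spirit of [NS1, GW2]. Let $k$ be an even integer with $\sqrt n\le k\le cn$, and put $N=\lceil k^2/n\rceil\le\varepsilon_0n$.

*A barrier with rich topology.* Fix an embedded $(d-1)$-torus $\Sigma$ (a point if $d=1$) with a collar $\Sigma\times[-1,1]\subset(-1,1)^d$. By Weierstrass approximation, fix a polynomial $H$ that is less than $-2$ on one boundary component of the collar and greater than $2$ on the other.

Let $T_k$ be the Chebyshev polynomial, and let $e\in\{0,1\}$ have the parity of $n$. On $S^d$ define
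$$g=X_0^{\,e}\,H\big(T_k(X_1),\dots,T_k(X_d)\big).$$
Then $|g|\le C$. Also, $g$ has the parity of $n$ and degree at most $Ck\le n/2$. So $g$ is the restriction of a form of degree $n$, which we also call $g$.

Consider the region $\{X_0>0,\ |X_j|\le1/(2\sqrt d)\text{ for }j\ge1\}$ of $S^d$. It embeds in $\mathbb{RP}^d$, and $X_0>1/2$ there. The polynomial $T_k$ has at least $ck$ full monotone branches on $[-1/(2\sqrt d),1/(2\sqrt d)]$. So the region contains at least $ck^d$ disjoint copies of the collar, each with $g<-1$ on one boundary component and $g>1$ on the other.

Suppose that $\sup_{S^d}|P-\eta g|\le\eta$ for some $\eta>0$, and that $Z_n$ is smooth. In each collar, $Z_n$ is a closed hypersurface homologous to $\Sigma$ modulo $2$. Its projection to $\Sigma$ has degree one modulo $2$, so it is onto in homology by Poincaré duality (compare [LS]). Hence $b_i(Z_n)\ge ck^d$ for every $0\le i<d$.

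*The norm of the barrier.* Let $g_\ell$ be the components of $g$ in spherical harmonics, with $L^2$ norms taken for the uniform probability measure. By [FLL] (see also [DL, §2]), $\|g\|^2=\sum_\ell\|g_\ell\|_{L^2}^2/\lambda_\ell$, where
$$\lambda_\ell=\frac{\Gamma(\frac{d+1}2)\,\Gamma(\frac{n+\ell}2+1)}{\Gamma(\frac{n+\ell+d+1}2)}\;2^{-n}\binom n{(n-\ell)/2}.$$
Stirling's formula gives $\lambda_\ell\ge cn^{-d/2}e^{-C\ell^2/n}$ for $\ell\le n/2$. So we can take $\eta=e^{-CN}$ with $\|\eta g\|^2\le n^{d/2}$. The Gaussian shift formula and the symmetry of the event $\{\sup|P|\le\eta\}$ give
$$\mathbb P\big(\sup|P-\eta g|\le\eta\big)\ge e^{-n^{d/2}/2}\;\mathbb P\big(\sup|P|\le\eta\big).$$

*A small-ball bound.* In each $N$-cell of each chart, expand $f=\sum_\alpha f_\alpha y^\alpha$. By Lemma 4 and Cauchy's estimates, the centred Gaussian $f_\alpha$ has standard deviation at most $e^{CN}4^{-|\alpha|}$. If $|f_\alpha|\le\eta\,2^{-d-|\alpha|}$ for all $\alpha$ and all cells, then $\sup_{S^d}|P|\le\eta$.

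By Šidák's inequality [S], the probability of an intersection of symmetric slabs under a centred Gaussian law is at least the product of their probabilities. With $\xi$ a standard Gaussian, one cell contributes at least
$$\prod_\alpha\mathbb P\big(|\xi|\le e^{-CN}2^{|\alpha|}\big)\ge e^{-C'N^{d+1}}.$$
There are at most $C(n/N)^{d/2}$ cells. Therefore
$$\mathbb P\big(b_i(Z_n)\ge ck^d\text{ for all }i<d\big)\ge\exp(-CN^{1+d/2}n^{d/2})\ge\exp(-C'k^{d+2}/n).$$
Taking $k\asymp m^{1/d}$ completes the proof. ∎

## 7. Proof of Theorem 2

Fix $i$ and put $V=n^{d/2}$. Call a sequence of random variables $Y_n$ *regular* if $V^{-1}\log\mathbb Ee^{sY_n}$ converges, for all real $s$, to a finite differentiable function of $s$.

**Proposition 9.** For all $\delta,\lambda>0$ there is a regular sequence $Y_n$, defined on an extension of the probability space, such that for all large $n$,
$$\mathbb P\big(|b_i(Z_n)-Y_n|>\delta V\big)\le e^{-\lambda V}.$$

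*Proof.* Call an event *negligible* if its probability is $O(e^{-2\lambda V})$. We make four replacements. Each changes the value by at most $\delta V/4$ outside a negligible event. All parameters are chosen independently of $n$.

*Step 1: localisation.* For $R\ge1$, use the grid of Section 5 with $q=\lfloor\sqrt n/R\rfloor$, so that $h\sqrt n\to R$. In each chart, the $(d-1)$-skeleton is covered by $CV/R$ cubes of side $n^{-1/2}$. If $\delta R$ is large, (11) and (3) give
$$\mathbb P\Big(\Big|b_i(Z_n)-\sum_Qb_i(Z_n\cap Q)\Big|>\frac{\delta V}4\Big)\le C\exp\big(-c\delta(\delta R)^{1/d}V\big).$$
Fix $R$ so that this event is negligible.

*Step 2: bounding the summands.* A union of at most $\theta V$ cubes $Q$ is covered by $CR^d\theta V$ cubes of side $n^{-1/2}$. There are at most $2^{CV}$ such unions. For small $\theta$, (9) and (3) show that the probability that one of them has $\sum b_i(Z_n\cap Q)>\delta V/4$ is at most
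$$C\,2^{CV}\exp\Big(-c\delta\Big(\frac{\delta}{R^d\theta}\Big)^{1/d}V\Big).$$
Fix $\theta$ so that this event is negligible, and put $L=\delta/\theta$. Outside the event, at most $\theta V$ cubes have $b_i(Z_n\cap Q)>L$, and together they contribute at most $\delta V/4$. So we may replace each summand by $\min(L,b_i(Z_n\cap Q))$.

*Step 3: reduction to finitely many values.* Write $Q=x_Q+h[0,1]^d$ and $f_Q(y)=f(x_Q+hy)$. Let $\mathcal K$ be the set of $u\in C^1([0,1]^d)$ such that:

* $|u|$, $|\nabla u|$ and the Lipschitz constant of $\nabla u$ are at most $A$;
* $|u|+|\nabla_\tau u|\ge\eta$ on every closed face $\tau$, including the cube itself, where $\nabla_\tau$ is the tangential gradient.

Call $Q$ *bad* if $f_Q\notin\mathcal K$. This is a version of the instability condition of [NS1]. Put $\theta'=\delta/(4L)$. We claim that $A$ and $\eta$ can be chosen so that having more than $\theta'V$ bad cubes is negligible.

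By Lemma 4 with $N=1$ and Cauchy's estimates, $\sum_Q\|f_Q\|_{C^2}^2\le C(R,\lambda)V$ outside a negligible event. So for large $A$, at most $\theta'V/2$ cubes violate the first condition.

Fix an $\eta$-net of each face $\tau$, with at most $C\eta^{-\dim\tau}$ points. If $Q$ violates only the second condition, then $|f_Q|+|\nabla_\tau f_Q|\le(1+2A)\eta$ at a net point of some face $\tau$. This constrains $\dim\tau+1$ Gaussian variables.

Suppose there are at least $\theta'V/2$ such cubes. Then $r=\lceil c\theta'V\rceil$ of them lie in one chart at mutual distance at least $Cn^{-1/2}$. Lemma 5, with $N=1$, $B=e$ and $p_z=1$, applies to any choice of one point from each of these cubes. A union bound over cubes, faces and net points bounds the probability by $2^{CV}(C(A)\eta)^r$. This is negligible for small $\eta$, which proves the claim.

The set $\mathcal K$ is compact in $C^1$. The zero set of each $u\in\mathcal K$ is transverse to all faces. By Thom's isotopy lemma,
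$$\beta(u)=\min\big(L,b_i(\{u=0\})\big)$$
is locally constant on $\mathcal K$. Its finitely many level sets are therefore compact and at positive uniform distance from each other. By equicontinuity, their images under evaluation on a sufficiently fine finite set $\{y_1,\dots,y_l\}$ are disjoint compact sets.

Hence there is a Lipschitz function $\varphi:\mathbb R^l\to[0,L]$ with $\varphi(u(y_1),\dots,u(y_l))=\beta(u)$ on $\mathcal K$. Put $X_Q=(f_Q(y_1),\dots,f_Q(y_l))$. Replacing the sum by $\sum_Q\varphi(X_Q)$ changes it by at most $L\theta'V=\delta V/4$ outside a negligible event.

*Step 4: independent blocks.* Let $w$ be a large integer. In each chart, group the cubes into blocks with $w^2$ cubes per side. Discard incomplete blocks, and discard the cubes within $w$ steps of the boundary of their block. This changes the sum by at most $(C/w+o(1))LV$.

Let $X$ be the vector of all remaining $X_Q$, and let $\Gamma$ be its covariance matrix. Let $\Gamma'$ be obtained from $\Gamma$ by setting the entries between different blocks to zero. It is positive semidefinite.

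Points in different blocks are at projective distance at least $cwh$. The covariance at distance $s$ has absolute value $\cos^ns\le e^{-ns^2/2}$. Summing along rows gives $\|\Gamma-\Gamma'\|_{\rm op}\le\kappa(w)$, where $\kappa(w)\to0$ as $w\to\infty$, uniformly in $n$.

On an extension of the probability space, write $X=\Gamma^{1/2}\xi$, with $\xi$ a standard Gaussian vector. Put $X'=\Gamma'^{1/2}\xi$ and
$$Y_n=\sum_{Q\text{ remaining}}\varphi(X'_Q).$$
For positive semidefinite matrices, $\|\Gamma^{1/2}-\Gamma'^{1/2}\|_{\rm op}\le\|\Gamma-\Gamma'\|_{\rm op}^{1/2}$. Therefore
$$\sum_{Q\text{ remaining}}|\varphi(X_Q)-\varphi(X'_Q)|\le C\operatorname{Lip}(\varphi)\sqrt{V\kappa(w)}\;|\xi| .$$
Outside a negligible event, $|\xi|^2\le C(l,\lambda)V$. For large $w$, the total error in this step is thus at most $\delta V/4$.

It remains to check regularity. The variable $Y_n$ is a sum of independent, uniformly bounded block sums. Let $\mathfrak g_x$ be the quadratic form of the round metric in the chart. Uniformly for $x\in\Omega$ and bounded $u,u'$,
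$$\mathbb E\,f(x+hu)f(x+hu')\longrightarrow\exp\big(-R^2\mathfrak g_x(u-u')/2\big).$$
Let $\Psi(x,s)$ be the logarithmic moment generating function of a block sum under this limiting covariance. It is continuous in $x$. Convergence of Riemann sums gives
$$V^{-1}\log\mathbb Ee^{sY_n}\longrightarrow\frac{d+1}{(Rw^2)^d}\int_\Omega\Psi(x,s)\,dx .$$
The limit is finite and differentiable in $s$, because the block sums are bounded. ∎

**Proof of Theorem 2.** Let $Y_n^j$ be given by Proposition 9 with $\delta=1/j$ and $\lambda=j$. By the Gärtner–Ellis theorem [DZ, Theorem 2.3.6], $Y^j_n/V$ satisfies an LDP with a convex good rate function $\mathcal J_j$. By differentiability at $s=0$, the function $\mathcal J_j$ has exactly one zero $x_j$.

The variables $Y_n^j/V$ are exponentially good approximations of $b_i(Z_n)/V$. By [DZ, Theorem 4.2.16(a)], the latter satisfies a weak LDP with rate function
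$$\mathcal I_i(x)=\sup_{r>0}\ \liminf_{j\to\infty}\ \inf_{|x'-x|<r}\mathcal J_j(x').$$
Theorem 1(a) gives exponential tightness. Hence the full LDP holds and $\mathcal I_i$ is good.

Rate functions are unique, so the formula also holds along every subsequence of $j$. We may therefore replace $\liminf$ by $\limsup$. The resulting expression is convex in $x$.

For each $j$, the event $|b_i(Z_n)/V-x_j|>2/j$ has exponentially small probability. By the LDP lower bound, all zeros of $\mathcal I_i$ lie within $2/j$ of $x_j$. A good rate function attains its infimum $0$, so $\mathcal I_i$ has exactly one zero $\nu_i$. Exponential concentration follows from the LDP upper bound and goodness.

Theorem 1(a) also gives uniform integrability, so $\mathbb E\,b_i(Z_n)/V\to\nu_i$. By [GW2], $\nu_i>0$.

Finally, apply Theorem 1 with $m$ proportional to $xV$, for large $x$. Part (a) gives $\mathcal I_i(x)\ge cx^{1+2/d}$. Part (b) gives $\inf_{[x,\infty)}\mathcal I_i\le Cx^{1+2/d}$. By convexity, this infimum equals $\mathcal I_i(x)$ when $x\ge\nu_i$. ∎

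## 8. Proof of Theorem 3

Realise $F(x)=e^{-x\cdot x/2}\sum_{\alpha\in\mathbb N^d}\xi_\alpha x^\alpha/\sqrt{\alpha!}$, and use the same $\xi_\alpha$ for the coefficients of $P(1,x)$. By dominated convergence, $f(\cdot/\sqrt n)\to F$ almost surely, locally uniformly on $\mathbb C^d$.

Fix $I$ and a grid of mesh at least $1$. The critical points of $F$ on its flats are almost surely nondegenerate. Each is therefore a limit of critical points of $f(\cdot/\sqrt n)$ on the same flat. Apply (3) to the rescaled unit neighbourhood of $U$ and use Fatou's lemma. This shows that (3) holds for $F$, with $v$ counting unit cubes. The case $I=\{1,\dots,d\}$ is part (a).

Besides (3), the proof of Proposition 9 uses Lemmas 4 and 5 only with $N=1$. Their constants do not depend on $n$. So the bound on local suprema passes to $F$ by Fatou's lemma, and the density bound passes to $F$ by convergence of covariances. Section 5 applies to $F$ as well, since compact semianalytic sets are triangulable.

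Now run Section 7 with the single chart $[-T,T]^d$, with $V=T^d$, and with mesh $T/\lfloor T/R\rfloor$. In Step 4, the limiting covariance is $e^{-R^2|u-u'|^2/2}$ at every position. Exponential tightness follows from (10) and (3). This proves the LDP for $b_i$, together with convexity and uniqueness of the zero.

The number of components contained in the open box differs from $b_0(\{F=0\}\cap[-T,T]^d)$ by at most $b_0(\{F=0\}\cap\partial[-T,T]^d)$. By (10) and (3) with $v\le CT^{d-1}$, this exceeds $\delta T^d$ with probability at most $C\exp(-c\delta(\delta T)^{1/d}T^d)$ for large $T$. The two normalised counts are thus exponentially equivalent and satisfy the same LDP [DZ, Theorem 4.2.13]. ∎
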